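\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A_m}
\newcommand{\B}{\mathcal B_m}
\newcommand{\nb}{\mathcal N}
\newcommand{\ball}{\mathbf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dirac}[1]{[\![#1]\!]}

\title{Near neighbour search in the space of unordered $m$-tuples\\ with a transportation metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
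\maketitle

\begin{abstract}
Let $1<p\le\infty$. We consider unordered $m$-tuples of points in $\R^n$ with the $p$-Wasserstein distance, or in an open set $\Omega\subsetneq\R^n$ with the partial transportation metric of Figalli and Gigli. These spaces include point clouds with the quadratic transportation cost and persistence diagrams with the bottleneck distance.

For every $\eps>0$, we show that $N$ tuples can be stored in space $N^{1+\eps}$ so that near neighbour queries are answered in time $N^{\eps}$, both up to factors polynomial in $m$ and $n$, with approximation $O_\eps(\log\log m)$. The approximation is independent of $n$, $p$ and $\Omega$. The guarantees previously available at this cost, including those given by bi-Lipschitz embeddings of Almgren type, were powers of $m$. For $p=\infty$ our bound matches Indyk's bound for the special case of $\ell_\infty^m$.
\end{abstract}

\section{Introduction}

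Point clouds, spectra and persistence diagrams are all finite collections of points with no preferred order, and two such collections are naturally compared by matching their points. On the space
\[
\A(\R^n)=\Big\{\sum_{i=1}^m\dirac{x_i}: x_1,\dots,x_m\in\R^n\Big\}
\]
of \emph{unordered $m$-tuples}, where $\dirac a$ is the Dirac mass at $a$, this leads to the \emph{$p$-Wasserstein distance}
\begin{equation}\label{wass}
W_p(x,y)=\min_{\pi\in\Sigma_m}\big\|\big(d(x_i,y_{\pi(i)})\big)_{i=1}^m\big\|_{\ell_p}.
\end{equation}
For $p=\infty$ it is known as the \emph{bottleneck distance}. If the points lie in an open set $\Omega\subsetneq\R^n$, one may also leave a point unmatched at the price of its distance to $\partial\Omega$. This gives the \emph{partial} transportation metric $Wb_p$ of Figalli and Gigli \cite{FG} on the space $\B(\Omega)$ of tuples of at most $m$ points.

Almgren \cite{almgren} proved that $\A(\R^n)$ bi-Lipschitz embeds into a Euclidean space, and Bate and Garc\'ia Pulido \cite{BGP} embedded $(\B(\Omega),Wb_2)$ into Hilbert space with distortion $O_n(m^{n+5/2})$. One of the main reasons for seeking such embeddings is that they make Euclidean algorithms available, the basic example being similarity search. In the \emph{near neighbour problem} with radius $r$ and approximation $D$, one must store a set of $N$ tuples so as to answer the following queries. Given a tuple $y$ within distance $r$ of a stored tuple, return, with probability at least $2/3$, a stored tuple within distance $Dr$ of $y$. We call a solution \emph{efficient} if it uses space $N^{1+\eps}$ and query time $N^\eps$, up to factors polynomial in $m$ and $n$. Euclidean space has efficient solutions with $D$ depending only on $\eps$, and approximate \emph{nearest} neighbour search reduces to this problem in any metric space \cite{HIM}.

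For $p=1$ the Wasserstein distance is induced by a norm, and embeddings into $\ell_1$ give polylogarithmic approximations \cite{charikar,IT,AIK}. Such embeddings must lose a factor of order $\log m$ even in the plane \cite{GO}. Jayaram, Waingarten and Zhang \cite{JWZ} obtained approximation $\widetilde O(\log m)$ in every dimension by adapting the construction to the data.

Much less is known for $p>1$, where $W_p(x,y)$ is no longer a function of $x-y$. Andoni, Naor and Neiman \cite{ANN1} pointed out that no non-trivial search algorithm was known for $W_2$ even over $\R^3$, and proved non-embeddability theorems that help to explain this \cite{ANN1,ANN2}. Comparing $W_p$ with $W_1$ loses a factor $m^{1-1/p}$. For the bottleneck distance, constant approximation is possible in space exponential in $m$ \cite{fasy}. To our knowledge, all efficient solutions in the literature for a fixed $p>1$ have approximation polynomial in $m$.

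In this article we reduce the approximation to $\log\log m$.

\begin{theorem}\label{main-intro}
Let $0<\eps<1$, $1<p\le\infty$, $m\ge4$ and $n\ge 1$. Consider either $(\A(\R^n),W_p)$ or $(\B(\Omega),Wb_p)$, where $\Omega\subset\R^n$ is non-empty, open and proper. For any $N$ tuples and any radius, there is a randomised data structure for the near neighbour problem with approximation
\[
C\log\log m,
\]
expected size at most $Cnm^cN^{1+\eps}$ and expected query time at most $Cnm^cN^{\eps}$. It can be built in expected polynomial time. Here $C$ depends only upon $\eps$ and $c$ is an absolute constant.
\end{theorem}

The set $\Omega$ enters only through the distance of each point to $\partial\Omega$, which we regard as part of the input. Note that both spaces contain a rescaled copy of the unit cube of $\ell_p^m$. Any embedding into Hilbert space therefore has distortion at least $m^{|1/2-1/p|}$, which is $\sqrt m$ for the bottleneck distance.

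To prove Theorem \ref{main-intro}, we show that every finite set $P$ of tuples either has a large subset of diameter $O(r\log\log m)$, or \emph{splits} into smaller sets between which a query can be routed efficiently (see Theorem \ref{dichotomy}). Dichotomies of this kind go back to Indyk \cite{indyk}. They underlie data dependent hashing \cite{AR} and its extension to normed spaces through non-linear spectral gaps and average distortion \cite{ANNRW1,ANNRW2,KNT}.

In Section \ref{sec-ground} we reduce to the case where most tuples are close to being supported on a single set $X$ of $m^{O(1)}$ points. In the absence of a norm, we then use only the fact that the measures on $X$ within distance $t$ of a given tuple form a convex set. Section \ref{sec-convex} contains a concentration principle for such families of convex sets. Unless $P$ splits, whenever a small proportion of the sets meet an $\ell_1$ ball, almost all of them meet a much smaller box once $t$ is increased by $O(r\log\log m)$.

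Concentration alone does not bound $W_p$, since a single misplaced point can determine the bottleneck distance. In Section \ref{sec-cluster} we use it twice. First we find, close to most tuples, measures that dominate a common measure. Then we show that these measures can be chosen to differ by flows small enough to be carried by the common part. The proof is concluded in Section \ref{sec-final}.

We mention an application to persistent homology. Persistence diagrams with at most $m$ points form the space $\B(U)$ for $U=\{(a,b)\in\R^2:b>a\}$, see \cite{DL}. Thus a database of diagrams can be searched efficiently, with approximation $O(\log\log m)$, in both the $2$-Wasserstein and the bottleneck distance.

Finally, any improvement in the order of our approximation for $p=\infty$ would improve Indyk's bound for $\ell_\infty^m$, see Remark \ref{sharp}.

\section{Unordered tuples and the shortcut metric}\label{sec-prelim}

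For a metric space $(Z,d)$, we write $\A(Z)$ for the unordered $m$-tuples in $Z$ with the metric \eqref{wass}. For finitely supported measures $\mu,\nu$ of mass $m$, we let $W_p(\mu,\nu)$ be the minimum of $\|d\|_{L_p(\gamma)}$ over all couplings $\gamma$ of $\mu$ and $\nu$. This is a metric and, by Birkhoff's theorem, it extends \eqref{wass}.

\begin{definition}
Let $\Omega\subset\R^n$ be non-empty, open and proper, and let $x,y\in\B(\Omega)$. To a partial matching between the points of $x$ and $y$, associate the vector that lists the distances between matched points and the distances from unmatched points to $\partial\Omega$. Then $Wb_p(x,y)$ is the least $\ell_p$ norm of such a vector.

The \emph{shortcut metric} on $\Omega^*=\Omega\cup\{\partial\}$ is given by $\delta(a,\partial)=\dist(a,\partial\Omega)$ and
\[
\delta(a,b)=\min\{\|a-b\|,\ \dist(a,\partial\Omega)+\dist(b,\partial\Omega)\},\qquad a,b\in\Omega.
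\]
\end{definition}

The following observation is from \cite[Section 3]{BGP}.

\begin{lemma}\label{pad}
Padding with copies of $\partial$ embeds $(\B(\Omega),Wb_p)$ isometrically into $(\mathcal A_{2m}(\Omega^*),W_p)$.
\end{lemma}

\begin{proof}
A partial matching extends to a bijection of no greater cost by pairing each unmatched point with a copy of $\partial$. Conversely, given a bijection, keep only the pairs in $\Omega\times\Omega$ for which $\delta(a,b)=\|a-b\|$. This does not increase the cost, because $\|(s,t)\|_{\ell_p}\le s+t$ for $s,t\geq 0$.
\end{proof}

\begin{notation}
For the remainder of the paper $(Z,d)$ is either $\R^n$ or $(\Omega^*,\delta)$, and we work in $\A(Z)$. By scaling, the radius is $1$, and we write $x\sim y$ if $W_p(x,y)\le1$. We fix $0<\eps<1$ and set
\[
\ell=\max\{m,\ell_0\},\qquad M=\ell^{15},
\]
where $\ell_0$ is a sufficiently large integer depending only upon $\eps$. The letter $C$ denotes constants depending only upon $\eps$, the letter $c$ in an exponent denotes an absolute constant, and logarithms are to base $2$.
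\end{notation}

Operations on real numbers have unit cost. The only other computation we need is to minimise a weighted $\ell_q$ norm over a polyhedron of polynomial size, together with the dual problem. We treat these convex programs as solved exactly in polynomial time (see Remark \ref{precision}).

We will use the multiplicative weights method in the following form.

\begin{theorem}[see \cite{AHK}]\label{mw}
Let $k\in\N$, $V\ge1$ and $b\in\R$. Suppose that a procedure, given any strictly positive probability vector $\theta\in\R^k$, returns $g\in[-V,V]^k$ with $\langle\theta,g\rangle\le b$. Then one can make $O(V^2\log 2k)$ calls to the procedure, with inputs computed adaptively in polynomial time, so that every coordinate of the average of the returned vectors is at most $b+1/20$.
\end{theorem}

\section{Splitting a finite set of tuples}\label{sec-ground}

Until Section \ref{sec-final} we fix a finite non-empty set $P\subset\A(Z)$. We call $\rho(Q)=|Q|/|P|$ the \emph{proportion} of $Q\subset P$.

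\begin{definition}\label{split-def}
A \emph{routing} is a random finite family of subsets $P_i\subset P$, together with a random rule that assigns a set of indices $I(y)$ to each $y\in\A(Z)$. We require that the number of indices, the space needed to store the rule and the time needed to evaluate it are at most $Cnm^c$ in expectation. If $i\in I(y)$, we say that $y$ \emph{visits} $P_i$.

A routing is a \emph{splitting} if $\rho(P_i)\le1-1/M$ always holds and
\begin{enumerate}
\item[(S1)] $\E\sum_i\rho(P_i)^{1+\eps}\le1$;
\item[(S2)] $\E\sum_{i\in I(y)}\rho(P_i)^{\eps}\le1$ for every $y\in\A(Z)$;
\item[(S3)] $\E\max\{\rho(P_i)^{-\eps}: i\in I(y),\ x\in P_i\}\ge1$ whenever $x\in P$ and $y\sim x$, where $\max\emptyset=0$.
\end{enumerate}
\end{definition}

These conditions will control the space, the query time and the probability of success respectively. The phrase ``\emph{unless $P$ splits, one can find}'' will mean that an algorithm running in expected polynomial time produces either a splitting or the object described.

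It suffices to route a fixed proportion of $P$, provided that this is done cheaply.

\begin{lemma}\label{peel}
Let $Q\subset P$ with $\rho(Q)\ge1/8$. Suppose that a routing $(P_i)$ always satisfies $\rho(P_i)^\eps\le1/2$, and that
\[
\E\sum_i\rho(P_i)^{1+\eps}\le\frac\eps8,\qquad \E\sum_{i\in I(y)}\rho(P_i)^\eps\le\frac\eps8\quad\text{for all }y.
\]
Suppose also that, whenever $x\in Q$ and $y\sim x$, with probability at least $1/2$ the tuple $y$ visits a set containing $x$. Then adding the set $P\setminus Q$, visited by every $y$, gives a splitting.
\end{lemma}

\begin{proof}
Every set has proportion at most $7/8$. Conditions (S1) and (S2) follow from $(7/8)^\eps\le1-\eps/8$. The maximum in (S3) is at least $1$ if $x\notin Q$, and is at least $2$ with probability at least $1/2$ if $x\in Q$.
\end{proof}

\subsection{Reduction to a finite ground set}

As in \cite{JWZ}, we form a ground set by sampling from $P$. A tuple that is far from being supported on this set contains points near which few other tuples have mass, and it can be recognised by those points. To do so we combine the Gaussian hashing of \cite{DIIM} with the min-wise hashing of \cite{broder}.

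\begin{proposition}\label{ground}
There is an integer $D_0$, depending only upon $\eps$, with the following property. Unless $P$ splits, one can find $X\subset Z$ with $|X|\le2\ell^6$ such that the tuples of $P$ within distance $D_0$ of $\A(X)$ have proportion at least $3/4$.
\end{proposition}

\begin{proof}
Sample $\ell^5$ tuples independently and uniformly from $P$. Let $X$ consist of their points, together with $\partial$ if $Z=\Omega^*$, and set $R(a)=d(a,X)$. Call $x\in P$ \emph{typical} if, for every point $a$ of $x$, the tuples having a point at distance less than $R(a)$ from $a$ have proportion at most $\ell^{-4}$.

For a fixed $a$, consider the smallest closed ball centred at $a$ that meets a proportion greater than $\ell^{-4}$ of the tuples. The condition on $a$ can fail only if every sampled tuple misses this ball, which has probability at most $e^{-\ell}$. Hence $x$ is atypical with probability at most $me^{-\ell}\le1/16$. Resampling if necessary, we may suppose that the atypical tuples have proportion at most $1/8$.

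The distance from $x$ to $\A(X)$ is $\|(R(x_i))_i\|_{\ell_p}$. Let $Q$ be the set of typical tuples for which this exceeds $D_0$. If $X$ does not satisfy the conclusion, then $\rho(Q)\ge1/8$. In this case we construct a routing as in Lemma \ref{peel}.

\emph{Colouring points.} Points with $R(a)=0$ receive the colour $0$. Take independent uniform variables $U_0,\dots,U_h\in[0,1)$ and standard Gaussian vectors $g_1,\dots,g_h\in\R^n$. If $R(a)>0$, let $j=\lfloor\log R(a)+U_0\rfloor$ and give $a$ the label
\[
\lambda(a)=\big(j,\lfloor2^{-j}\langle g_1,a\rangle+U_1\rfloor,\dots,\lfloor2^{-j}\langle g_h,a\rangle+U_h\rfloor\big)\in\mathbb Z^{h+1}.
\]
Its colour is $1+\lfloor\ell^5\{\xi_0+\langle\xi,\lambda(a)\rangle\}\rfloor$, where $(\xi_0,\xi)$ is uniform in $[0,1)^{h+2}$ and the braces denote the fractional part. Two distinct labels receive the same colour with probability $\ell^{-5}$.

Note that $R(a)/2<2^j<2R(a)$. Suppose that $d(a,b)\ge R(a)>0$ and that $b$ has the same value of $j$. Then $\|a-b\|\ge2^{j-1}$, so the remaining coordinates of the two labels agree independently, each with probability at most an absolute constant less than $1$. We may thus choose $h=O(\log\ell)$ so that
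\begin{equation}\label{far-colour}
d(a,b)\ge R(a)>0\quad\Longrightarrow\quad\mathbb P(a,b\text{ have the same colour})\le2\ell^{-5}.
\end{equation}

Suppose instead that $D_1d(a,b)<R(a)$, where $D_1\ge4$. Then $R(b)>0$ and $|\log R(a)-\log R(b)|\le2/D_1$. Moreover $d(a,b)=\|a-b\|$; for $Z=\Omega^*$ this holds because $\partial\in X$. The labels therefore agree with probability at least $(1-2/D_1)^{h+1}$. We fix an integer $D_1$, depending only upon $\eps$, so large that
\begin{equation}\label{near-colour}
D_1d(a,b)<R(a)\quad\Longrightarrow\quad\mathbb P(a,b\text{ have the same colour})\ge\ell^{-\eps/8},
\end{equation}
and set $D_0=5^{\lceil8/\eps\rceil}D_1$.

\emph{Keys of tuples.} Choose $k$ uniformly from $\{\min\{2^i,m\}:i\ge0\}$, a set of at most $2\log\ell$ numbers. Also choose a uniformly random ordering of $\{0,\dots,\ell^5\}\times\{1,\dots,m\}$. Given a tuple $y$, \emph{select} its $k$ points with the largest values of $R$, breaking ties by a fixed rule. Let $S(y)$ be the set of pairs $(\chi,i)$ such that at least $i$ selected points have colour $\chi$, so that $|S(y)|=k$. The \emph{key} of $y$ is the colour in the first element of $S(y)$.

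Let $x\in Q$ and $y\sim x$, with the points numbered so that $\|(d(x_i,y_i))_i\|_{\ell_p}\le1$. Let $k(t)$ be the least number of entries that must be deleted from $(R(x_i))_i$ to leave a vector of norm at most $t$. Since $k(D_1)\le m$ and $k(D_0)\ge1$, there is a $t\ge D_1$ with
\[
k(5t)\ge\ell^{-\eps/8}k(t)>0.
\]
With probability at least $1/(2\log\ell)$ we have $k(t)\le k\le2k(t)$. In this case, since $R$ is $1$-Lipschitz, the norm of $(R(x_i))_i$ is
\begin{itemize}
\item at most $t$ on the indices not selected in $x$;
\item at most $t+2$ on the indices not selected in $y$;
\item at most $D_1\le t$ on the indices with $R(x_i)\le D_1d(x_i,y_i)$.
\end{itemize}
These bounds sum to at most $5t$. Hence at least $k(5t)\ge\ell^{-\eps/8}k/2$ indices lie in none of the three classes. By \eqref{near-colour}, the expected number of elements of $S(x)\cap S(y)$ with non-zero colour is then at least $\ell^{-\eps/4}k/2$. Since $|S(x)\cup S(y)|\le2k$, the tuples $x$ and $y$ have the same non-zero key with probability at least $\ell^{-\eps/4}/(8\log\ell)$.

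Since $x$ is typical, \eqref{far-colour} shows that, whenever $R(x_i)>0$, the tuples having a point of the colour of $x_i$ have expected proportion at most $3\ell^{-4}$. With probability at least $1-3/\ell$, all of these proportions are at most $\ell^{-2}$.

Now partition $Q$ according to keys, discard the classes of proportion greater than $\ell^{-2}$, and let each tuple visit the class of its own key. For $x,y$ as above, $y$ visits a class containing $x$ with probability at least
\[
\frac{\ell^{-\eps/4}}{8\log\ell}-\frac3\ell\ge\ell^{-\eps/2}.
\]
Take the union of $\lceil\ell^{\eps/2}\rceil$ independent copies of this routing. The probability becomes at least $1/2$, and both sums in Lemma \ref{peel} are at most $\lceil\ell^{\eps/2}\rceil\ell^{-2\eps}\le\eps/8$.
\end{proof}

\section{Concentration of convex systems}\label{sec-convex}

Rather than mapping each tuple to a point of a linear space, we associate with it an increasing family of convex sets.

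\begin{definition}
Let $E$ be a non-empty set with $|E|\le M$. A \emph{convex system} is a family of possibly empty polyhedra $K_t(y)\subset\R^E$, for $t\in\N$ and $y\in\A(Z)$, such that
\begin{equation}\label{interleave}
K_t(x)\subset K_{t+1}(y)\quad\text{whenever }x\sim y.
\end{equation}
We require that $K_t(y)$ be the projection of a polyhedron defined by at most $Cm^c$ inequalities, which can be computed from $t$ and $y$ in time $Cnm^c$.
\end{definition}

In particular $K_t(y)$ increases with $t$, which we refer to as \emph{time}. Throughout this section we fix a convex system. We will measure its concentration using the following sets.

\begin{definition}
For $1<q<\infty$ and $w\in(0,\infty)^E$, let
\[
\ball_q(w)=\Big\{u\in\R^E:\sum_ew_e|u_e/w_e|^q\le\sum_ew_e\Big\},\qquad \ball_\infty(w)=\prod_e[-w_e,w_e].
\]
A translate of $\ball_q(w)$ is a \emph{$q$-ball} of \emph{size} $\sum_ew_e$, and an $\infty$-ball is also called a \emph{box}. A set is \emph{popular at time $t$} if it meets $K_t(x)$ for at least half of the $x\in P$.
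\end{definition}

Note that $\ball_q(\lambda w)=\lambda\ball_q(w)$ for $\lambda>0$.

\subsection{Increasing the proportion}

We begin with Indyk's ball growing argument \cite{indyk}.

\begin{lemma}\label{grow}
Let $\ball$ be an $\ell_1$ ball or a $q$-ball with $1<q\le\infty$, and let $a_t$ be the proportion of $x\in P$ for which $\ball$ meets $K_t(x)$. Suppose that $1/M\le\lambda\le1/4$ and $a_t\ge\lambda$. Unless $P$ splits, $a_{t'}\ge1-\lambda$ for all $t'\ge t+C\log\log(1/\lambda)$.
\end{lemma}

\begin{proof}
Suppose that $s\ge t$ and $a_{s+2}<1-\lambda$. Set
\[
P_1=\{x\in P:\ball\cap K_{s+2}(x)\ne\emptyset\},\qquad P_2=\{x\in P:\ball\cap K_s(x)=\emptyset\}.
\]
Both sets have proportion at most $1-\lambda$. Let $y$ visit $P_1$ if $\ball$ meets $K_{s+1}(y)$, and $P_2$ otherwise. By \eqref{interleave}, the set visited by $y$ contains every $x\in P$ with $x\sim y$. Thus (S2) and (S3) hold, and we have a splitting unless
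\[
a_{s+2}^{1+\eps}+(1-a_s)^{1+\eps}>1.
\]
This inequality implies both $a_{s+2}>a_s^{1/(1+\eps)}$ and $1-a_{s+2}<(1-a_s)^{1+\eps}$. The first estimate takes the proportion from $\lambda$ to $1/2$ in $C\log\log(1/\lambda)$ steps, and the second takes it from $1/2$ to $1-\lambda$ in as many again.
\end{proof}

\subsection{Decreasing the size}

The size of a $2$-ball can be reduced using random hyperplanes, as in \cite{charikar}.

\begin{lemma}\label{shrink}
There is $0<\beta<1$, depending only upon $\eps$, with the following property. Suppose that a $2$-ball of size $\sigma$ is popular at time $t$. Unless $P$ splits, one can find a $2$-ball of size $(1-\beta)\sigma$ that is popular at time $t+C$.
\end{lemma}

\begin{proof}
Choose $\beta\le1/25$ so small that
\begin{equation}\label{beta}
(1+2\beta)(19/20)^\eps\le1\le(1-5\sqrt\beta)(20/19)^\eps.
\end{equation}
After a translation, the given ball is the unit ball of a Euclidean norm $|\cdot|$. By Lemma \ref{grow}, there is a time $s\le t+C$ at which we may choose $u(x)\in K_s(x)$ with $|u(x)|\le1$ for a proportion at least $1-\beta$ of the $x\in P$.

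Consider the balls of radius $1-\beta$ centred at $0$ or at one of the points $u(x)$. If one of them meets $K_{s+2}(x')$ for a proportion at least $\beta$ of the $x'\in P$, then Lemma \ref{grow} completes the proof. Suppose that none does. Let $Q$ be the set of $x$ for which $u(x)$ is defined and all points of $K_{s+2}(x)$ have norm greater than $1-\beta$. Then $\rho(Q)\ge1-2\beta$.

For a standard Gaussian vector $g$, let $Q_\pm=\{x\in Q:\pm\langle g,u(x)\rangle>0\}$. At least $(1-5\beta)|P|^2$ ordered pairs $x,x'\in Q$ satisfy $|u(x)-u(x')|>1-\beta$. Since both norms lie in $(1-\beta,1]$, the angle between such vectors is at least $\pi/4$. Hence
\[
\E\,2\rho(Q_+)\rho(Q_-)\ge\frac{1-5\beta}4\ge\frac15.
\]
This random variable never exceeds $1/2$, and is at most $1/10$ if $\min_\pm\rho(Q_\pm)<1/20$. Therefore the event $\min_\pm\rho(Q_\pm)\ge1/20$ has probability at least $1/5$. We condition $g$ on this event and set $P_\pm=Q_\pm\cup(P\setminus Q)$. Then $\rho(P_\pm)\le19/20$ and $\rho(P_+)+\rho(P_-)\le1+2\beta$, so (S1) follows from \eqref{beta}.

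Given $y$, let $v$ be the point of least norm in $K_{s+1}(y)$, and let $y$ visit $P_+$ or $P_-$ according to the sign of $\langle g,v\rangle$. If $v$ is zero or undefined, the choice is arbitrary. Condition (S2) is immediate, as is (S3) for $x\notin Q$.

If $x\in Q$ and $y\sim x$, then
\[
u(x)\in K_{s+1}(y)\subset K_{s+2}(x).
\]
Thus $|v|>1-\beta$ and, by convexity, $\langle u(x),v\rangle\ge|v|^2$. The angle between $u(x)$ and $v$ has cosine at least $1-\beta$, and so is at most $\pi\sqrt\beta$. After conditioning, $g$ separates the two vectors with probability at most $5\sqrt\beta$. Now (S3) follows from \eqref{beta}.
\end{proof}

\subsection{Increasing the exponent}

Next we show that $q-1$ can be multiplied by a fixed factor in constant time, in analogy with hypercontractivity \cite{bonami}. The routing is a locality sensitive filter on coordinates. Related filters for set similarity appear in \cite{CP,AK}. Set $\alpha=\eps/2$.

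\begin{lemma}\label{young}
Let $1<q<\infty$, $q'=1+(1+\alpha)(q-1)$ and $1/q'+1/s=1$. For $A,B\ge0$ and $G=\min\{A,B^{1/(1-\alpha)}\}$,
\[
A^{1/q}B^{1/s}\le1+A+B+G^{1+\alpha}.
\]
\end{lemma}

\begin{proof}
Since $(1-\alpha)/s=(1-\alpha^2)(q-1)/q'$ and $q\le q'\le(1+\alpha)q$, we have
\[
\frac1q+\frac{1-\alpha}s\le1\qquad\text{and}\qquad\frac1{(1+\alpha)q}+\frac1s\le1.
\]
If $A\le1$, then $A^{1/q}B^{1/s}\le1+B$, so suppose that $A>1$. If $B\le A^{1-\alpha}$, the first inequality gives $A^{1/q}B^{1/s}\le A$. Otherwise $G=A$, and the second inequality gives $A^{1/q}B^{1/s}\le\max\{A^{1+\alpha},B\}$.
\end{proof}

\begin{lemma}\label{raise}
Let $q,q'$ be as in Lemma \ref{young}, and suppose that a $q$-ball of size $\sigma$ is popular at time $t$. Unless $P$ splits, one can find a $q'$-ball of size at most $C\sigma$ that is popular at time $t+C$. The constant $C$ does not depend upon $q$.
\end{lemma}

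\begin{proof}
After a translation the ball is $\ball_q(w)$. Choose $u(x)\in K_t(x)\cap\ball_q(w)$ for all $x$ in a set $Q'$ of proportion at least $1/2$. Define
\[
b_e=\Big(\frac1{|Q'|}\sum_{x\in Q'}|u_e(x)|^q\Big)^{1/q},\qquad w'_e=w_e+b_e+\frac\sigma{|E|}.
\]
Jensen's inequality with the weights $w_e/\sigma$ gives $\sum_eb_e\le\sigma$, so that $\sigma'=\sum_ew'_e\le3\sigma$. Set $\omega_e=w'_e/\sigma'$ and $A_e(x)=|u_e(x)/w'_e|^q$. Using $w'_e\ge w_e$, $w'_e\ge b_e$ and $\omega_e\ge1/(3M)$ in turn, we obtain
\begin{equation}\label{moments}
\sum_e\omega_eA_e(x)\le1,\qquad\frac1{|P|}\sum_{x\in Q'}A_e(x)\le1,\qquad A_e(x)\le3M.
\end{equation}

Let $\kappa=\eps\alpha/8$, $\tau_0=2^{1/\eps}$ and $\Lambda=3+\tau_0^{1+\alpha}+2/\kappa$. If $\ball_{q'}(\Lambda w')$ meets $K_{t+2}(x)$ for at least a quarter of the $x\in P$, then Lemma \ref{grow} completes the proof. Otherwise the set
\[
Q=\{x\in Q':K_{t+2}(x)\cap\ball_{q'}(\Lambda w')=\emptyset\}
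\]
has proportion at least $1/4$, and we construct a routing as in Lemma \ref{peel}.

The indices are the points $(e,\tau)$ of a Poisson process on $E\times[\tau_0,3M]$ with intensity $\kappa\,\omega_e\tau^\alpha\,\mathrm d\tau$. Their expected number is at most $9M^2$. Set
\[
P_{e,\tau}=\{x\in Q:A_e(x)\ge\tau\}.
\]
By \eqref{moments}, $\rho(P_{e,\tau})\le1/\tau$. Hence $\rho(P_{e,\tau})^\eps\le1/2$ and
\[
\E\sum_{(e,\tau)}\rho(P_{e,\tau})^{1+\eps}\le\kappa\int_1^\infty\tau^{-1-\alpha}\,\mathrm d\tau=\frac\eps8.
\]

Given $y$, we look for $v\in\R^E$ such that, with $s$ conjugate to $q'$,
\begin{equation}\label{certificate}
\sum_e\omega_e|v_e|^s\le1\qquad\text{and}\qquad\sum_e\omega_ev_e\frac{u_e}{w'_e}\ge\Lambda\quad\text{for all }u\in K_{t+1}(y).
\end{equation}
If there is none, $y$ visits nothing. Otherwise, we fix such a $v$ independently of the Poisson process, set $B_e=|v_e|^s$, and let $y$ visit $P_{e,\tau}$ whenever $\tau\le B_e^{1/(1-\alpha)}$. Then
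\[
\E\sum_{(e,\tau)\in I(y)}\rho(P_{e,\tau})^\eps\le\kappa\sum_e\omega_e\int_0^{B_e^{1/(1-\alpha)}}\tau^{-\alpha}\,\mathrm d\tau=\frac\kappa{1-\alpha}\sum_e\omega_eB_e\le\frac\eps8.
\]

Finally, let $x\in Q$ and $y\sim x$. The convex set $K_{t+1}(y)$ lies in $K_{t+2}(x)$ and so is disjoint from $\ball_{q'}(\Lambda w')$. By separation, \eqref{certificate} has a solution. Since $u(x)\in K_{t+1}(y)$, Lemma \ref{young} and \eqref{moments} give
\[
\Lambda\le\sum_e\omega_eA_e(x)^{1/q}B_e^{1/s}\le3+\sum_e\omega_eG_e^{1+\alpha},
\]
where $G_e=\min\{A_e(x),B_e^{1/(1-\alpha)}\}\le3M$. The set $P_{e,\tau}$ contains $x$ and is visited by $y$ precisely when $\tau\le G_e$. The number of such indices is Poisson with mean at least
\[
\frac\kappa{1+\alpha}\Big(\sum_e\omega_eG_e^{1+\alpha}-\tau_0^{1+\alpha}\Big)\ge1,
\]
and so is non-zero with probability at least $1/2$.
\end{proof}

\subsection{From an \texorpdfstring{$\ell_1$}{l1} ball to a box}

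We now combine the three operations. The double logarithm arises because $q-1$ only has to range from $1/\log M$ to $\log M$.

\begin{proposition}\label{box}
There is an integer $T\le C\log\log M$, independent of the convex system, with the following property. Suppose that an $\ell_1$ ball of radius $\sigma>0$ meets $K_t(x)$ for a proportion at least $1/M$ of the $x\in P$. Unless $P$ splits, one can find a box of size at most $\sigma/1000$ that meets $K_{t+T}(x)$ for a proportion at least $1-1/M$ of the $x\in P$.
\end{proposition}

\begin{proof}
Let $q_j=1+(1+\alpha)^j$, and let $k\le C\log\log M$ be the least integer with $(1+\alpha)^k\ge\log M$. By Lemma \ref{grow}, the given ball is popular at time $t+C\log\log M$. For $q=q_{-k}$ we have $|E|^{q-1}\le2$. If $\|u\|_1\le\sigma$ and $w_e=2\sigma/|E|$, then
\[
\sum_ew_e^{1-q}|u_e|^q\le(2\sigma/|E|)^{1-q}\sigma^q\le2\sigma.
\]
Thus the given ball lies in a $q_{-k}$-ball of size $2\sigma$.

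Apply Lemma \ref{raise} $k$ times to reach $q_0=2$, then Lemma \ref{shrink} $k'$ times, and then Lemma \ref{raise} another $k$ times. We obtain a popular $q_k$-ball $z+\ball_{q_k}(w)$ of size $\sigma'\le2C^{2k}(1-\beta)^{k'}\sigma$. For a suitable $k'\le C\log\log M$, this is at most $\sigma/4000$.

Set $w'_e=w_e+\sigma'/|E|$. Every $u\in\ball_{q_k}(w)$ satisfies $|u_e/w'_e|^{q_k}\le\sigma'/w'_e\le M$, and so $|u_e|\le2w'_e$. Hence the box $z+\ball_\infty(2w')$, which has size $4\sigma'$, is popular. A final application of Lemma \ref{grow} completes the proof.
\end{proof}

\section{Constructing a set of small diameter}\label{sec-cluster}

We now apply Proposition \ref{box} to Wasserstein balls. If any of its applications produces a splitting, we stop. We fix the following notation until the end of the section.

\begin{notation}
Let $X$ be given by Proposition \ref{ground}, and let $Q_0$ be the set of tuples of $P$ within distance $D_0$ of $\A(X)$. For $x\in Q_0$, choose $\hat x\in\A(X)$ with $W_p(x,\hat x)\le D_0$. Regarding measures on $X$ as elements of $\R^X$, set
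\[
\mu=\frac1{|P|}\sum_{x\in Q_0}\hat x,\qquad Y=\Big\{a\in X:\mu(a)\ge\frac1{4|X|}\Big\}.
\]
Let $Q$ be the set of $x\in Q_0$ for which $\hat x$ is supported on $Y$. Since $\rho(Q_0\setminus Q)\le\mu(X\setminus Y)\le1/4$, we have $\rho(Q)\ge1/2$.

For $y\in\A(Z)$, let $\nb_t(y)$ be the set of measures $\nu$ on $X$ of mass $m$ with $W_p(y,\nu)\le t$, and let
\[
\nb'_t(y)=\{\nu\in\nb_t(y):\nu(a)\ge\mu(a)/4\text{ for all }a\in Y\}.
\]
Finally, set $t_1=D_0+T$, $t_2=t_1+T$ and $H=t_2+D_0$.
\end{notation}

The sets $\nb_t(y)$ and $\nb'_t(y)$ are defined by linear constraints on a coupling, and they satisfy \eqref{interleave} by the triangle inequality. Thus both form convex systems.

\subsection{A common lower bound}

\begin{lemma}\label{lower}
Unless $P$ splits, $\nb'_{t_1}(x)\ne\emptyset$ for a proportion at least $15/16$ of the $x\in P$.
\end{lemma}

\begin{proof}
Given a strictly positive probability vector $\theta$ on $Y$, consider the convex system
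\[
K_t(y)=\Big\{u\in\R^Y:\sum_au_a=\frac12\text{ and, for some }\nu\in\nb_t(y),\ 0\le u_a\le\theta_a\frac{\nu(a)}{\mu(a)}\text{ for all }a\Big\}.
\]
Let $f(x)=\sum_{a\in Y}\theta_a\hat x(a)/\mu(a)$ for $x\in Q_0$, and $f(x)=0$ otherwise. This function has mean $1$ on $P$ and is bounded by $4m|X|$. Hence $f\ge1/2$ on a set of proportion at least $1/(8m|X|)\ge1/M$. For $x$ in this set, $K_{D_0}(x)$ is non-empty and lies in the $\ell_1$ ball of radius $1/2$ centred at $0$.

Proposition \ref{box} gives a box $z+\ball_\infty(w)$ of size at most $1/2000$ that meets $K_{t_1}(x)$ for all $x$ outside a set of proportion at most $1/M$. Set $g_a=\max\{z_a-w_a,0\}/\theta_a$. Any $u$ in such an intersection satisfies
\[
\theta_ag_a\le u_a\le\theta_ag_a+2w_a.
\]
The second inequality gives $\langle\theta,g\rangle\ge1/3$. The first shows that each non-exceptional $x$ has a measure $\nu\in\nb_{t_1}(x)$ with $\nu(a)\ge g_a\mu(a)$ on $Y$. In particular, $0\le g_a\le4m|X|$.

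Apply Theorem \ref{mw} to the vectors $-g$. After $O(\ell^{14}\log\ell)\le M/16$ calls, the average of the vectors $g$ is at least $1/4$ in every coordinate. The tuples that are never exceptional have proportion at least $15/16$. For each such $x$, the average of the corresponding measures $\nu$ lies in $\nb'_{t_1}(x)$.
\end{proof}

\subsection{A common bound on flows}

Next we describe the flows that can be carried by the measure $\mu$.

\begin{definition}
Let $F=Y\times X$ if $p<\infty$, and $F=\{(a,b)\in Y\times X:d(a,b)\le H\}$ if $p=\infty$. For $J\in\R^F$, set
\[
\dv J=\sum_{(a,b)\in F}J(a,b)\big(\dirac b-\dirac a\big).
\]
The \emph{loads} of $J$ are the numbers
\[
L_a(J)=\frac1{\mu(a)}\sum_b|J(a,b)|\quad(a\in Y),\qquad L_*(J)=\sum_{(a,b)\in F}|J(a,b)|\Big(\frac{d(a,b)}H\Big)^p,
\]
where $L_*=0$ if $p=\infty$. For a strictly positive probability vector $\theta$ on $Y\cup\{*\}$, we set $L_\theta=\sum_i\theta_iL_i$. This is a weighted $\ell_1$ norm on $\R^F$.
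\end{definition}

In the next proof we apply Proposition \ref{box} about $\log m$ times. Each application starts again from time $t_1$, and only the centre is carried over from one to the next. For this reason the times do not accumulate.

\begin{lemma}\label{one-theta}
Let $\theta$ be a strictly positive probability vector on $Y\cup\{*\}$. Unless $P$ splits, one can find $z\in\R^X$ and $\gamma\in[0,\infty)^F$ with $L_\theta(\gamma)\le1/100$ such that, for all $x\in P$ outside a set of proportion at most $1/M$, there is a measure
\begin{equation}\label{representation}
\nu_x=z+\dv J_x+r_x\in\nb'_{t_2}(x)\qquad\text{with}\qquad|J_x|\le\gamma,\quad\|r_x\|_1\le\frac1{100}.
\end{equation}
\end{lemma}

\begin{proof}
Define a norm on $\R^X$ by
\[
\|\zeta\|_\theta=\min\{L_\theta(J)+\|r\|_1:\zeta=\dv J+r\}.
\]
Let $Q_\theta$ be the set of $x\in Q$ for which $\nb'_{t_1}(x)\ne\emptyset$ and
\[
\theta_*+\sum_{a\in Y}\theta_a\frac{\hat x(a)}{\mu(a)}\le4.
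\]
By Lemma \ref{lower} and Markov's inequality, $\rho(Q_\theta)\ge1/2-1/16-1/4=3/16$.

If $x\in Q_\theta$ and $\nu\in\nb_{t_2}(x)$, then $W_p(\hat x,\nu)\le H$. An optimal coupling $J$ of $\hat x$ and $\nu$ therefore belongs to $\R^F$, and satisfies $\dv J=\nu-\hat x$, $L_a(J)=\hat x(a)/\mu(a)$ and $L_*(J)\le1$. Hence
\begin{equation}\label{return}
\|\nu-\hat x\|_\theta\le4\qquad\text{for all }x\in Q_\theta\text{ and }\nu\in\nb_{t_2}(x).
\end{equation}

Call $(z,\sigma)$ \emph{admissible} if the $x\in Q_\theta$ with $\|\hat x-z\|_\theta\le\sigma$ have proportion at least $1/M$ in $P$. The pair $(0,m)$ is admissible. Given an admissible pair, consider the convex system
\[
K_t(y)=\{(J,r)\in\R^F\times\R^X:z+\dv J+r\in\nb'_t(y)\}.
\]
It has at most $2|X|^2\le M$ coordinates, which we rescale so that $L_\theta(J)+\|r\|_1$ becomes the $\ell_1$ norm. By \eqref{return}, the $\ell_1$ ball of radius $\sigma+4$ centred at $0$ meets $K_{t_1}(x)$ for a proportion at least $1/M$ of the $x\in P$.

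Apply Proposition \ref{box}. In the original coordinates, the resulting box has a centre $(J_0,r_0)$ and half side lengths $(\gamma,w)$ with
\begin{equation}\label{box-size}
L_\theta(\gamma)+\|w\|_1\le\frac{\sigma+4}{1000}.
\end{equation}
Set $z'=z+\dv J_0+r_0$. For all $x$ outside a set of proportion at most $1/M$, there is a measure
\[
\nu_x=z'+\dv J_x+r_x\in\nb'_{t_2}(x)\qquad\text{with}\qquad|J_x|\le\gamma,\quad|r_x|\le w.
\]
If such an $x$ lies in $Q_\theta$, then \eqref{return} and \eqref{box-size} give
\[
\|\hat x-z'\|_\theta\le\sigma':=4+\frac{\sigma+4}{1000}.
\]
Thus $(z',\sigma')$ is admissible. After $O(\log 2m)$ repetitions we have $\sigma\le5$. In one further repetition the right hand side of \eqref{box-size} is less than $1/100$, as required.
\end{proof}

\begin{proposition}\label{all-loads}
Unless $P$ splits, one can find $P'\subset P$ with $\rho(P')\ge15/16$, $z\in\R^X$ and $\gamma\in[0,\infty)^F$ such that every load of $\gamma$ is at most $1/8$, and every $x\in P'$ has a measure as in \eqref{representation}.
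\end{proposition}

\begin{proof}
Given $\theta$, apply Lemma \ref{one-theta} to the average of $\theta$ and the uniform probability vector. The resulting $\gamma$ satisfies $L_\theta(\gamma)\le1/50$, and each of its loads is at most $|Y|+1$. We apply Theorem \ref{mw} to the vectors of loads, noting that loads are linear on $[0,\infty)^F$. After at most $M/16$ calls, every load of the average of the $\gamma$ is at most $1/50+1/20\le1/8$.

Let $P'$ consist of the tuples that are never exceptional. The conditions in \eqref{representation} are jointly convex in $(z,\gamma,\nu_x,J_x,r_x)$, so they are preserved by averaging over the calls.
\end{proof}

\subsection{Bounding the diameter}

It remains to turn the flows into couplings, and to remove the error $r_x$ using the fact that tuples have integer multiplicities.

\begin{theorem}\label{dichotomy}
Unless $P$ splits, one can find $P'\subset P$ with $\rho(P')\ge15/16$ and diameter at most $8H\le C\log\log M$.
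\end{theorem}

\begin{proof}
Let $P'$ be given by Proposition \ref{all-loads} and let $x,x'\in P'$. Then
\[
\nu_{x'}-\nu_x=\dv J+r,
\]
where every load of $J$ is at most $1/4$ and $\|r\|_1\le1/50$. Let $J^+$ and $J^-$ be the positive and negative parts of $J$, and set
\[
\eta=\nu_x+\dv J^+,\qquad\eta'=\nu_{x'}+\dv J^-,
\]
so that $\eta'-\eta=r$. For each $a\in Y$,
\[
\sum_bJ^+(a,b)\le\mu(a)/4\le\nu_x(a).
\]
Hence $\eta$ is a non-negative measure, obtained from $\nu_x$ by moving the mass $J^+(a,b)$ from $a$ to $b$ and leaving the rest in place. The bound on $L_*$, or the definition of $F$ if $p=\infty$, gives $W_p(\nu_x,\eta)\le H$. Thus $W_p(x,\eta)\le2H$, and similarly $W_p(x',\eta')\le2H$.

There is a coupling of $\eta$ and $\eta'$ with mass at most $\|r\|_1\le1/2$ off the diagonal. Glue it to optimal couplings of $x$ with $\eta$ and of $\eta'$ with $x'$, and discard the mass that passes through the off-diagonal part. We obtain a doubly substochastic $m\times m$ matrix $\Gamma$ of total mass at least $m-1/2$ for which, by Minkowski's inequality,
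\[
\|d(x_i,x'_j)\|_{L_p(\Gamma)}\le4H.
\]

Write $\Gamma$ as a convex combination of partial permutation matrices. Any of these that is not a permutation has mass at most $m-1$, so the permutations have total weight at least $1/2$. If $p<\infty$, one of them has cost at most $2^{1/p}\cdot4H$. If $p=\infty$, any of them with positive weight has cost at most $4H$. In either case $W_p(x,x')\le8H$.
\end{proof}

\section{The data structure}\label{sec-final}

In this section we apply Theorem \ref{dichotomy} recursively.

\begin{proof}[Proof of Theorem \ref{main-intro}]
By Lemma \ref{pad}, it suffices to consider $\A(Z)$. We construct a random tree in which each node $v$ has a non-empty set of tuples $P_v$, the root having all $N$ tuples. At each node we apply Theorem \ref{dichotomy} to $P_v$, using fresh randomness.

If the result is a splitting, the node stores its rule and has one child for each non-empty set. A query $y$ is passed to all of the children that it visits.

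Otherwise we obtain a set $P'$ of diameter at most $8H$. The node stores one tuple $x_v\in P'$, and has the single child $P_v\setminus P'$ if this is non-empty. A query $y$ returns $x_v$ if $W_p(y,x_v)\le8H+1$, and is passed to the child if not. In the latter case, no $x\in P'$ satisfies $x\sim y$.

Any tuple that is returned lies within distance $8H+1\le C\log\log m$ of the query. The size of $P_v$ decreases by a factor of at most $1-1/M$ from each level to the next, so the tree has $O(M\log 2N)$ levels. By (S1), (S2) and induction, on every level
\[
\E\sum_v|P_v|^{1+\eps}\le N^{1+\eps}\qquad\text{and}\qquad\E\sum_{v\text{ reached by }y}|P_v|^\eps\le N^\eps.
\]
Hence the expected number of nodes is $O(MN^{1+\eps}\log 2N)$, and the expected number reached by a query is $O(MN^\eps\log 2N)$. The sets $P_v$ need not be stored. Conditionally on $P_v$, a node takes expected space and query time at most $Cnm^c$, and is constructed in expected polynomial time.

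We claim that, if $x\in P_v$ and $y\sim x$, then the query started at $v$ returns a tuple with probability at least $|P_v|^{-\eps}$. We argue by induction on $|P_v|$. At a node of the second kind, either $x_v$ is returned or $x$ belongs to the child. At a splitting, the subtrees are built with fresh randomness, so the probability is at least
\[
\E\max\{|P_i|^{-\eps}:i\in I(y),\ x\in P_i\}\ge|P_v|^{-\eps}
\]
by (S3). This proves the claim.

Querying $\lceil2N^\eps\rceil$ independent trees therefore succeeds with probability at least $1-e^{-2}>2/3$. The total expected size is at most $Cnm^cN^{1+3\eps}$ and the expected query time is at most $Cnm^cN^{3\eps}$. Replacing $\eps$ by $\eps/3$ completes the proof.
\end{proof}

\begin{remark}\label{precision}
It is enough to solve the convex programs approximately. In Lemma \ref{grow}, one dilates $\ball$ by a factor $1+1/M$ at each time step. The outcome of an approximate intersection test then lies between those of the exact tests at two consecutive times, which only changes the constant $C$. In Lemma \ref{shrink} a cosine of $1-2\beta$ suffices after decreasing $\beta$, and in Lemma \ref{raise} one may double the radius of the ball that is separated.
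\end{remark}

\begin{remark}
The Euclidean structure was used only in Proposition \ref{ground}. If $Z$ is any finite metric space, we may instead take $X=Z$ and $\ell\ge\max\{m,|Z|,\ell_0\}$. This gives approximation $C\log\log(m|Z|)$ for $(\A(Z),W_p)$, with space $N^{1+\eps}$ and query time $N^\eps$ up to factors polynomial in $m$ and $|Z|$.
\end{remark}

\begin{remark}\label{sharp}
The map $u\mapsto\sum_{i=1}^m\dirac{3i+u_i}$ embeds $[0,1]^m\subset\ell_p^m$ isometrically into $\A(\R)$, and hence, after rescaling, into any $\B(\Omega)$. For $p=\infty$, the problem solved by Theorem \ref{main-intro} therefore contains near neighbour search in $\ell_\infty^m$. The best approximation known for that problem is Indyk's $O(\log\log m)$ \cite{indyk}, which is optimal in a decision tree model \cite{ACP}. We do not know whether a constant approximation is possible for $p=2$.
\end{remark}

\end{document}
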